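\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Critical $p$-Laplace equation on the Heisenberg group]{Positive entire solutions of the critical $p$-Laplace equation on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the Heisenberg group, the positive solutions of the critical $p$-Laplace equation are known for $p=2$. We classify them for all $p$ in a neighbourhood of $2$, assuming no finite energy, boundedness or symmetry. They are the translates and dilates of one function, the extremal of the $L^p$ Folland--Stein inequality. For the same $p$ we prove the Liouville theorem up to the Sobolev exponent and a Harnack inequality of Schoen type. These results extend to nearby anisotropic operators.
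\end{abstract}

\maketitle

\section{Introduction}

We study the equation
\begin{equation}\label{1.1}
-\Delta_p u=u^{\alpha-1}\qquad\text{in }\HH ,
\end{equation}
where $\HH$ is the Heisenberg group, $n\geq1$, $1<p<Q:=2n+2$, and
$$\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u).$$
Here $\HH=\R^{2n}\times\R$, with points $x=(z,t)$ and product
$$(z,t)(z',t')=\Big(z+z',\,t+t'+2\sum_{j=1}^n(z_{n+j}z_j'-z_jz_{n+j}')\Big).$$
The symbols $\nabla$, $\dv$, $\Delta=\Delta_2$ and the Sobolev spaces refer to the horizontal fields
$$X_j=\partial_{z_j}+2z_{n+j}\partial_t,\qquad X_{n+j}=\partial_{z_{n+j}}-2z_j\partial_t .$$
We write $\delta_r(z,t)=(rz,r^2t)$ and $|x|=(|z|^4+t^2)^{1/4}$. The balls of the distance $d(x,y)=|y^{-1}x|$ are denoted by $B_r(y)$, and $B_r=B_r(0)$.

For $\alpha=p^*:=\frac{Qp}{Q-p}$, (\ref{1.1}) is the Euler--Lagrange equation of the Folland--Stein inequality
\begin{equation}\label{1.2}
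S_p\|w\|_{L^{p^*}(\HH)}\leq\|\nabla w\|_{L^p(\HH)},\qquad w\in\dot W^{1,p}(\HH).
\end{equation}
If moreover $p=2$, it is the CR Yamabe equation. For $\alpha>p$ the set of solutions is invariant under
\begin{equation}\label{1.3}
u\mapsto u^{y,r}(x):=r^{a}u(y\,\delta_rx),\qquad a=\frac{p}{\alpha-p},\quad y\in\HH,\ r>0 .
\end{equation}

The Euclidean version of (\ref{1.1}) is now understood. Gidas--Spruck \cite{GS} and Serrin--Zou \cite{SZ} ruled out positive solutions below the Sobolev exponent. At that exponent the positive solutions are the Aubin--Talenti functions. This is due to Caffarelli--Gidas--Spruck \cite{CGS} for $p=2$, and the finite energy case was completed by V\'etois \cite{Ve} and Sciunzi \cite{Sc}. After the work of Catino--Monticelli--Roncoroni \cite{CMR}, Ou \cite{Ou} removed the energy assumption in $\R^N$ for $p\geq\frac{N+1}{3}$. The remaining exponents were settled by Zhang \cite{Zh}. See Le \cite{Le} for anisotropic operators and He--Sun--Wang \cite{HSW} for manifolds with nonnegative Ricci curvature.

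On $\HH$ there is a comparable theory for $p=2$. In the subcritical case Ma--Ou \cite{MO} proved nonexistence. In the critical case one has the solution
\begin{equation}\label{1.4}
U(z,t)=(2n)^n\big((1+|z|^2)^2+t^2\big)^{-n/2},
\end{equation}
and Jerison--Lee \cite{JL} showed that the functions $U^{y,r}$ are the only positive solutions of finite energy. The energy assumption was removed by Catino--Li--Monticelli--Roncoroni \cite{CLMR} for $n=1$ and by J.~Li \cite{Li} for $n\geq2$. An independent proof by J.-H.~Li, Y.-L.~Liu and X.-N.~Ma is reported in \cite{Li}.

Much less is available for $p\neq2$. Positive supersolutions are excluded up to the Serrin exponent $\alpha=\frac{p(Q-1)}{Q-p}$ \cite{DM}. Extremals of (\ref{1.2}) exist \cite{Va}, and their rate of decay is known \cite{Lo}. The endpoint $p=1$ is Pansu's isoperimetric problem, for which see \cite{CKL}. One is led to ask:

\emph{are the positive solutions of (\ref{1.1}) unique up to (\ref{1.3}) when $\alpha=p^*$, and absent when $\alpha<p^*$?}

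We know of no exponent $1<p\neq2$ for which uniqueness has been proved, even among extremals. The method of \cite{JL,MO,Ou,SZ} relies on a tensor that vanishes on an explicit solution, and for $p\neq2$ no explicit solution is known. Moving planes and the Kelvin transform are not available either.

We answer the question for $p$ in a neighbourhood of $2$, and for a class of operators that need have no rotational symmetry. Let $\cF_\eps$ be the set of functions $F\in C^1(\R^{2n})\cap C^2(\R^{2n}\setminus\{0\})$ that are positively homogeneous of some degree $p$ and satisfy
$$|p-2|\leq\eps,\qquad \|D^2F(\xi)-I\|\leq\eps\quad\text{for }|\xi|=1 .$$
The function $|\xi|^p/p$ belongs to $\cF_\eps$ when $|p-2|\leq\eps$. Put $A=DF$ and consider
\begin{equation}\label{1.5}
-\Delta_Fu:=-\dv A(\nabla u)=u^{\alpha-1}.
\end{equation}

\begin{theorem}\label{Thm1}
For every $n\geq1$ there is $\eps=\eps(n)>0$ such that the following holds for all $F\in\cF_\eps$.
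\begin{enumerate}
\item[(i)] If $p<\alpha<p^*$, then (\ref{1.5}) has no positive solution in $\HH$.
\item[(ii)] If $\alpha=p^*$ and $u,\tilde u$ are positive solutions in $\HH$, then $\tilde u=u^{y,r}$ for some $y\in\HH$ and $r>0$. Moreover $u\in\dot W^{1,p}(\HH)$, and $(1+|x|)^{\frac{Q-p}{p-1}}u$ lies between two positive constants.
\item[(iii)] If $\alpha=p^*$ and $u$ is a positive solution in $B_{3R}$, then
$$\Big(\sup_{B_R}u\Big)\Big(\inf_{B_{2R}}u\Big)^{p-1}\leq C(n)R^{p-Q}.$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Cor1}
Let $|p-2|\leq\eps(n)$. There is a positive function $U_p$, depending only on $|z|$ and $|t|$, such that the positive solutions of (\ref{1.1}) with $\alpha=p^*$ are exactly the functions $U_p^{y,r}$. The extremals of (\ref{1.2}) are exactly their nonzero multiples.
\end{corollary}

For $p=2$ the theorem covers the nonisotropic sub-Laplacians $\sum_j\lambda_j(X_j^2+X_{n+j}^2)$ with all $\lambda_j$ close to $1$. The number $\eps(n)$ comes from compactness arguments and is not explicit. We do not settle the question in the whole range $1<p<Q$.

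As in \cite{Ou}, a solution is a function in $W^{1,p}_{loc}\cap L^\infty_{loc}$ that satisfies the equation weakly. It is continuous by Lemma \ref{lem2.2} below.

The case $p=2$ describes a solution only on bounded sets around its peaks. Two difficulties remain. First, since no energy bound is assumed, there could be infinitely many peaks, at arbitrary distances and scales. We exclude this by the sign of a Pohozaev integral. The idea goes back to Schoen's blow-up analysis (see \cite{YL}). It was used for the Euclidean $p$-Laplacian by Qin--Zhang \cite{QZ}, and a different way of isolating the bubbles on $\HH$ for $p=2$ is given in \cite{Li}. Second, $\nabla U$ vanishes on the whole $t$-axis, so the linear equation for the difference of two solutions may degenerate at every scale. We control this by an estimate for a negative power of $|\nabla u|$, in the spirit of Damascelli--Sciunzi \cite{DS}, which we derive from porosity.

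Section 2 contains the estimates that are uniform in $F$, the Pohozaev identity and the porosity argument. Theorem \ref{Thm1} and its corollary are proved in Section 3.

\section{Preliminaries}

This section has two parts. The first gives local estimates and the Pohozaev identity. The second measures the set where the gradient is small.

We write $\lesssim$ and $\simeq$ for inequalities whose constants do not depend on $F$ or on the solution. We always take $F\in\cF_\eps$ with $\eps\leq\frac1{10}$, and we decrease $\eps$ finitely many times, depending only on $n$. Harmonic means annihilated by $\Delta$. The fundamental solution $\Gamma$ of $-\Delta$ is a multiple of $|x|^{-2n}$, so harmonic functions are real analytic. For the theorems of Liouville, B\^ocher and Riesz on $\HH$ we refer to \cite{BLU}. From the case $p=2$ we use the following.

\begin{proposition}[\cite{MO,CLMR,Li,MU}]\label{pro2.1}
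Let $2<\alpha\leq2^*$, and let $u>0$ solve $-\Delta u=u^{\alpha-1}$ in $\HH$. Then $\alpha=2^*$ and $u=U^{y,r}$ for some $y,r$. Every solution $\phi\in\dot W^{1,2}(\HH)$ of
\begin{equation}\label{2.1}
-\Delta\phi=(2^*-1)U^{2^*-2}\phi
\end{equation}
is a linear combination of the partial derivatives $Y_1,\dots,Y_Q$ of $(y,r)\mapsto U^{y,r}$ at $(0,1)$, and these are linearly independent.
\end{proposition}

We also use the doubling lemma of Pol\'a\v cik--Quittner--Souplet \cite{PQS}. Suppose that $G(x)>0$ and that $G\geq0$ is continuous on $\overline B_{3\Lambda/G(x)}(x)$. Then there is a point $y$ with
\begin{equation}\label{2.2}
d(x,y)\leq\frac{2\Lambda}{G(x)},\qquad G(y)\geq G(x),\qquad G\leq2G(y)\ \text{ in }B_{\Lambda/G(y)}(y).
\end{equation}

\subsection{Local estimates and the Pohozaev identity}

For $(\xi,\zeta)\neq(0,0)$ let $\cA(\xi,\zeta)=\int_0^1D^2F(\zeta+\tau(\xi-\zeta))\,d\tau$. Then
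\begin{equation}\label{2.3}
A(\xi)-A(\zeta)=\cA(\xi,\zeta)(\xi-\zeta),\qquad \cA(\xi,\zeta)\simeq(|\xi|+|\zeta|)^{p-2}I .
\end{equation}
As $\eps\to0$, $\cA\to I$ locally uniformly away from $(0,0)$. For $e\in\R^{2n}$ put
$$A_e(\xi)=\frac{A(e+\xi)-A(e)}{(1+|e|)^{p-2}}=\cA\Big(\frac{e+\xi}{1+|e|},\frac{e}{1+|e|}\Big)\xi ,$$
so that $A_0=A$. The matrix here is comparable to $\omega I$, where $\omega=\big(\frac{|e|+|\xi|}{1+|e|}\big)^{p-2}$ lies between $1$ and $|\xi|^{p-2}$. Hence $|A_e(\xi)|\lesssim1+|\xi|^{1+\eps}$, and $A_e(\xi)\to\xi$ as $\eps\to0$, locally uniformly in $\xi$ and uniformly in $e$. It follows that, for vector fields $\xi$ that stay bounded in $L^{3/2}_{loc}$,
\begin{equation}\label{2.4}
A_e(\xi)-\xi\to0\quad\text{in }L^1_{loc}\quad\text{as }\eps\to0,\text{ uniformly in }e .
\end{equation}

H\"older continuity of the gradient is known for $p$-harmonic functions on $\HH$ \cite{MZ}. We need a right hand side and uniform constants, so we give a proof by Caffarelli's approximation method \cite{Ca}.

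\begin{lemma}\label{lem2.2}
Let $-\Delta_Fw=f$ in $B_2$, with $|w|\leq K$ and $|f|\leq K^{p-1}$. Then for $x,y\in B_1$,
$$|\nabla w(x)|\lesssim K,\qquad|\nabla w(x)-\nabla w(y)|\lesssim K\,d(x,y)^{1/2}.$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem2.2}]
Fix $s\in(2,2^*)$ and put $[w]_r=(|B_r|^{-1}\int_{B_r}|w|^s)^{1/s}$. If $h$ is harmonic in $B_1$ and $[h]_1\leq1$, then there is $\ell=c+e'\cdot z$ with $|c|+|e'|\leq C_0$ and $|h-\ell|\leq C_0|x|^2$ in $B_{1/2}$. Fix $\theta\leq\frac14$ with $C_0\theta^{1/2}\leq\frac12$.

We claim that there is $\eps_1>0$ with the following property. If $\eps\leq\eps_1$ and
$$-\dv A_e(\nabla w)=f\ \text{ in }B_1,\qquad[w]_1\leq1,\qquad|f|\leq\eps_1,$$
then $[w-\ell]_\theta\leq\theta^{3/2}$ for some $\ell=c+e'\cdot z$ with $|c|+|e'|\leq C_0$.

Test the equation with $\eta^3w$, where $\eta$ is a cut-off function. This gives
$$\int\eta^3\omega|\nabla w|^2\lesssim\int\eta^2\omega|\nabla w||w|+1 .$$
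The part of the right hand side where $\eta|\nabla w|\geq C|w|$, with $C$ large, is absorbed on the left. Elsewhere the integrand is $\lesssim1+|w|^{2+\eps}$. Thus $\int\eta^3|\nabla w|^{2-\eps}\lesssim1$. If the claim were false, a sequence of counterexamples with $\eps_1\to0$ would be eventually bounded in $W^{1,q}_{loc}(B_1)$ for every $q<2$. A subsequence would converge in $L^s_{loc}$, and the limit would be harmonic by (\ref{2.4}). This contradicts the choice of $\theta$.

To prove the lemma, divide $w$ by a large multiple of $K$, so that $|w|\leq1$ and $|f|\leq\eps_1/(1+2C_0)$. We construct $\ell_j=c_j+e_j\cdot z$, starting from $\ell_0=0$, with
$$[w-\ell_j]_{\theta^j}\leq\theta^{3j/2},\qquad|c_{j+1}-c_j|\leq C_0\theta^{3j/2},\qquad|e_{j+1}-e_j|\leq C_0\theta^{j/2}.$$
Given $\ell_j$, let $r=\theta^j$, $e=r^{-1/2}e_j$ and $\tilde w=r^{-3/2}(w-\ell_j)\circ\delta_r$. Then
$$-\dv A_e(\nabla\tilde w)=r^{1/2}(r^{1/2}+|e_j|)^{2-p}f\circ\delta_r .$$
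Since $|e_j|\leq2C_0$, the right hand side is bounded by $\eps_1$, and the claim provides $\ell_{j+1}$.

Do this at every $y\in B_1$ and let $j\to\infty$. We get a function $\ell_y$, affine in $z$ with bounded slope $e_y$, which approximates $w$ on $B_r(y)$ within $Cr^{3/2}$ in $L^s$ mean, for all $r\leq1$. Comparing $\ell_x$ and $\ell_y$ on a ball of radius $d(x,y)$ gives
$$|e_x-e_y|\lesssim d(x,y)^{1/2},\qquad|w(x)-\ell_y(x)|\lesssim d(x,y)^{3/2}.$$
So $\nabla w(y)=e_y$, and the lemma follows.
\end{proof}

In particular, a locally bounded sequence of solutions with locally bounded right hand sides has a subsequence that converges locally uniformly together with its gradient. Convergence of solutions is meant in this sense.

\begin{lemma}\label{lem2.3}
If $w>0$ and $|\Delta_Fw|\leq Kw^{p-1}$ in $B_2$, with $K\geq1$, then $|\nabla\log w|\lesssim K$ in $B_1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem2.3}]
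By scaling we may take $K=1$. Suppose that $\eps_k\to0$ and that $G_k=|\nabla\log w_k|$ exceeds $4k$ at some point of $B_1$. Take $y_k$ from (\ref{2.2}) with $\Lambda=k$, and put $r_k=1/G_k(y_k)$. The functions $w_k(y_k\delta_{r_k}x)/w_k(y_k)$ have logarithmic gradient at most $2$ in $B_k$. A subsequence converges to a positive harmonic function on $\HH$ whose gradient at $0$ has length $1$. This contradicts Liouville's theorem.
\end{proof}

Integrating along horizontal curves, we obtain a Harnack inequality on compact subsets of any connected open set where $|\Delta_Fw|/w^{p-1}$ is locally bounded.

Let $Z=\sum_iz_iX_i+2t\partial_t$ be the generator of the dilations. The Pohozaev identity involves $\partial_tw$, which we estimate by fractional difference quotients, following Domokos \cite{Do}.

\begin{proposition}\label{pro2.4}
Let $w>0$ solve $-\Delta_Fw=\mu w^{\alpha-1}$ in an open set $\Omega$, where $2\leq\alpha\leq p^*$ and $0\leq\mu\leq K$. If $w\leq K$ in an open set $\Omega_1\subset\Omega$, then $\|\partial_tw\|_{L^2(\Omega_2)}\leq C(n,K,\Omega_1,\Omega_2)$ for $\Omega_2\Subset\Omega_1$. Moreover, for $0\leq\eta\in C_0^\infty(\Omega)$,
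\begin{equation}\label{2.5}
\begin{split}
\Big(\frac Q{p^*}-\frac Q\alpha\Big)\mu\int\eta w^\alpha
={}&\int\Big(Zw+\frac Q{p^*}w\Big)A(\nabla w)\cdot\nabla\eta\\
&-\int\Big(F(\nabla w)-\frac\mu\alpha w^\alpha\Big)Z\eta .
\end{split}
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{pro2.4}]
Let $D_hw=w(z,t+h)-w(z,t)$, with $h>0$ small. Below, $\|\cdot\|$ is the $L^2$ norm on a subdomain of $\Omega_1$ that shrinks finitely many times. By Lemma \ref{lem2.2}, $\nabla w$ is bounded there.

Put $W=(|\nabla w|+|\nabla w+\nabla D_hw|)^{p-2}$. Subtract the equations for $w$ and its translate, and test with $\eta^2D_hw$. By (\ref{2.3}),
$$\int\eta^2W|\nabla D_hw|^2\lesssim\int\eta W|\nabla D_hw||D_hw|+\int\eta^2|D_hw|^2 .$$
If $p\geq2$, then $|\nabla D_hw|^{p-2}\leq W\lesssim1$. If $p<2$, then $W\gtrsim1$ and $(W|\nabla D_hw|)^{\frac p{p-1}}\leq W|\nabla D_hw|^2$. In both cases Young's inequality gives
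$$\|\nabla D_hw\|\lesssim\|D_hw\|^{\min\{2/p,\,p/2\}}\lesssim\|D_hw\|^{9/10}.$$
Since $(0,h)$ is a product of four horizontal elements of size $\simeq h^{1/2}$, we also have $\|D_h\psi\|\lesssim h^{1/2}\|\nabla\psi\|$ for every $\psi$. Hence $\|D_hw\|\lesssim h^\vartheta$ implies $\|D_h^2w\|\lesssim h^{\vartheta'}$ with $\vartheta'=\frac12+\frac9{10}\vartheta$. If $\vartheta'\neq1$, iterating the identity $D_h=\frac12(D_{2h}-D_h^2)$ gives $\|D_hw\|\lesssim h^{\min\{\vartheta',1\}}$. Starting from $\vartheta=\frac12$, we reach $\vartheta=1$ in two steps. This bounds $\partial_tw$.

It follows that $\lambda\mapsto w_\lambda=w\circ\delta_\lambda$ is differentiable in $L^1_{loc}$ at $\lambda=1$, with derivative $Zw$. Test the equation with $\eta(w_\lambda-w)$ and use the convexity of $F$:
\begin{align*}
\int(w_\lambda-w)\big(\mu\eta w^{\alpha-1}-A(\nabla w)\cdot\nabla\eta\big)&\leq\int\eta\big(F(\nabla w_\lambda)-F(\nabla w)\big)\\
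&=\int(\lambda^{p-Q}\eta\circ\delta_{1/\lambda}-\eta)F(\nabla w).
\end{align*}
Both sides vanish at $\lambda=1$, so their derivatives there agree:
$$-\frac\mu\alpha\int w^\alpha(Q\eta+Z\eta)-\int Zw\,A(\nabla w)\cdot\nabla\eta=\int\big((p-Q)\eta-Z\eta\big)F(\nabla w).$$
Testing with $\eta w$ gives $p\int\eta F(\nabla w)=\mu\int\eta w^\alpha-\int wA(\nabla w)\cdot\nabla\eta$. The last two identities yield (\ref{2.5}).
\end{proof}

The next lemma keeps $\alpha$ away from $p$.

\begin{lemma}\label{lem2.5}
There is $\sigma=\sigma(n)>0$ such that $\alpha\geq p+\sigma$ whenever $\alpha>p$ and (\ref{1.5}) has a positive solution in $\HH$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem2.5}]
Testing with $\eta^pu^{1-p}$ gives
$$\int_{B_R}\big(u^{\alpha-p}+|\nabla\log u|^p\big)\lesssim R^{Q-p}.$$
Let $l_j$ be the mean of $\log u$ over $B_{2^j}$. Poincar\'e's inequality gives $l_j\geq l_0-C_1j$, with $C_1=C_1(n)$. Jensen's inequality gives $(\alpha-p)l_j\leq C-jp\log2$. Letting $j\to\infty$, we get $(\alpha-p)C_1\geq p\log2$.
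\end{proof}

Decreasing $\sigma$ and then $\eps$, we assume from now on that $\eps\leq\sigma\leq p^*-p$.

\subsection{The set where the gradient is small}

We show that this set is mean porous in the sense of Koskela--Rohde \cite{KR}, and we estimate its measure by a version of their maximal function argument.

\begin{lemma}\label{lem2.6}
Let $-\Delta_Fw=f$ in $B_2$, with $|w|\leq K$ and $\mu\leq f\leq K\mu$, where $0<\mu\leq1$. Then
$$\int_{B_1}|\nabla w|^{-\beta}\leq C\mu^{-1},$$
where $\beta>0$ and $C$ depend only on $n$ and $K$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem2.6}]
For $x\in B_1$ and $r\leq\frac14$ let $m(x,r)=\sup_{B_r(x)}|\nabla w|$. Lemma \ref{lem2.2} and a test with a cut-off function give
\begin{equation}\label{2.6}
\mu r\lesssim m(x,r)^{p-1}\lesssim1 .
\end{equation}
Fix $\theta=\theta(n)\leq\frac14$ so small that the oscillation of $w$ in $B_{4\theta r}(x)$ is $\lesssim r\,m(x,r)$. By (\ref{2.6}), Lemma \ref{lem2.2} applies with a uniform constant to $(w(x\delta_{2\theta r}\,\cdot)-w(x))/(r\,m(x,r))$. Therefore
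\begin{equation}\label{2.7}
|\nabla w(y)-\nabla w(y')|\lesssim m(x,r)\big(d(y,y')/r\big)^{1/2},\qquad y,y'\in B_{2\theta r}(x).
\end{equation}

Let $J\geq J_0(n,K)$ be a large integer with $\theta^J\leq\mu$, and put
$$E=\{x\in B_1:|\nabla w(x)|<\theta^{4J}\}.$$
Fix $x\in E$ and write $m_j=m(x,\theta^j)$. By (\ref{2.6}), $m_1\lesssim1$ and $m_J\gtrsim\theta^{3J}$. Hence $m_{j+1}\geq\theta^8m_j$ for at least $J/2$ indices $j<J$. For such a $j$, choose $y\in\overline B_{\theta^{j+1}}(x)$ with $|\nabla w(y)|=m_{j+1}$. By (\ref{2.7}) there is $\tau=\tau(n,K)\in(0,\theta)$ such that
$$|\nabla w|\geq\tfrac12m_{j+1}\geq\theta^{4J}\quad\text{in }B_{\tau\theta^j}(y).$$
This ball misses $E$. So $B_{\tau\theta^j/2}(y)\subset H_j\cap B_{\theta^j}(x)$, where
$$H_j=\{y':\tfrac12\tau\theta^j\leq\dist(y',E)\leq\theta^j\}\subset B_2 .$$
The sets $H_j$ have bounded overlap. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. Fubini's theorem and the weak type $(1,1)$ inequality give
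\begin{align*}
J|E|&\lesssim\sum_{j\geq1}\int_E\frac{|H_j\cap B_{\theta^j}(x)|}{|B_{\theta^j}|}\,dx=\sum_{j\geq1}\int_{H_j}\frac{|E\cap B_{\theta^j}(y)|}{|B_{\theta^j}|}\,dy\\
&\lesssim\int_{B_2}\mathcal M\mathbf 1_E\lesssim|E|\log\frac C{|E|}.
\end{align*}
Thus $|E|\leq Ce^{-cJ}$. This means that, for some $\beta'>0$,
$$|\{x\in B_1:|\nabla w|<\lambda\}|\lesssim\lambda^{\beta'}\qquad\text{for }0<\lambda\leq(\theta\mu)^4 .$$
The lemma follows with $\beta=\min\{\beta'/2,1/4\}$.
\end{proof}

\section{Proof of Theorem \ref{Thm1}}

Most arguments of this section are by contradiction. A \emph{sequence of solutions} will mean positive solutions $u_k$ of (\ref{1.5}) with
$$F_k\in\cF_{\eps_k},\qquad\eps_k\to0,\qquad p_k+\sigma\leq\alpha_k\leq p_k^* .$$
We drop the index from $F$, $p$, $\alpha$, from the exponent $a$ in (\ref{1.3}), and from $\gamma=\frac{Q-p}{p-1}$. Note that $\gamma\to2n$, and that $a\to n$ if $\alpha\to2^*$.

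For a solution $u$ put $M=u^{1/a}$, so that $-\Delta_Fu=M^pu^{p-1}$. Let
$$K_0=1+\sup_{\HH}|x|\,U(x)^{1/n}<\infty .$$
We call a set $B$ \emph{simple} for $u$ if there is a point $y\in\HH$, called a pole, such that
$$d(x,y)M(x)\leq K_0\qquad\text{for all }x\in B .$$
This notion is invariant under (\ref{1.3}). The main step is Lemma \ref{lem3.3}, which says that balls of a definite size are simple. Two lemmas on a single peak come first.

\begin{lemma}\label{lem3.1}
Let $u_k$ be a sequence of solutions, and let $B^k$, a ball or $\HH$, be simple for $u_k$. Suppose that $M_k$ attains its supremum over $B^k$ at $x_k$, and that $M_k(x_k)\dist(x_k,\HH\setminus B^k)\to\infty$. Then
$$d(x,x_k)M_k(x)\leq2K_0\quad\text{in }B^k,$$
$\alpha\to2^*$, and $u_k^{x_k,\lambda_k}\to U$ for $\lambda_k=2n/M_k(x_k)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem3.1}]
If $y$ is a pole, then
$$d(x,x_k)M_k(x)\leq d(x,y)M_k(x)+d(y,x_k)M_k(x_k)\leq2K_0 .$$
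On balls that exhaust $\HH$, the function $u_k^{x_k,\lambda_k}$ has its maximum $(2n)^a$ at the origin. So every subsequence has a further subsequence that converges to a positive solution of $-\Delta u=u^{\alpha_\infty-1}$, with $2<\alpha_\infty\leq2^*$. By Proposition \ref{pro2.1}, $\alpha_\infty=2^*$ and the limit is some $U^{y,r}$. Its maximum is $(2n)^n$ and is attained at $0$, so it equals $U$.
\end{proof}

\begin{lemma}\label{lem3.2}
Let $L_k\to\infty$, where $L_k=\infty$ is allowed, and let $\Lambda_k\to\infty$. Let $u_k$ be a sequence of solutions in $B_{\Lambda_kL_k}$ such that $\alpha\to2^*$, $u_k\to U$, and $|x|M_k(x)\leq2K_0$ in $B_{4L_k}$.
\begin{enumerate}
\item[(a)] Let $r_k\leq L_k$ be finite with $r_k\to\infty$, and put $m_k=\min_{|x|=r_k}u_k$. Then $r_k^am_k\to0$, and $m_k^{-1}u_k\circ\delta_{r_k}\to|x|^{-2n}$ in $B_4\setminus\{0\}$.
\item[(b)] For large $k$ and $|x|\leq L_k$ we have $u_k(x)\simeq(1+|x|)^{-\gamma}$, with constants independent of $k$.
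\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem3.2}]
Call a radius $r$ good for $u_k$ if the maximum of $|x|^{2n}u_k$ on $\{r\leq|x|\leq2r\}$ is at most $2^{1/4}$ times its minimum. Since $|x|^{2n}U$ tends to a positive constant at infinity, there is $R_0$ such that this ratio is at most $2^{1/8}$ for $U$ and all $r\geq R_0$. Let $\rho_k$ be the supremum of those $\rho\leq L_k$ for which all radii in $[R_0,\rho]$ are good for $u_k$. Then $\rho_k\to\infty$. Chaining dyadic annuli gives
\begin{equation}\label{3.1}
u_k(x)\lesssim(1+|x|)^{-2n+\frac14}\qquad\text{for }|x|\leq\rho_k .
\end{equation}

We first prove (a) when $r_k\leq\rho_k$. By (\ref{3.1}), $r_k^am_k\to0$. The function $h_k=m_k^{-1}u_k\circ\delta_{r_k}$ satisfies
$$-\Delta_Fh_k=\mu_kh_k^{\alpha-1}\quad\text{in }B_{\Lambda_k},\qquad\mu_k=(r_k^am_k)^{\alpha-p}\to0 ,$$
and $\mu_kh_k^{\alpha-p}\leq(2K_0/|x|)^p$ in $B_4$. By Lemmas \ref{lem2.2} and \ref{lem2.3}, a subsequence converges in $B_4\setminus\{0\}$ to a positive harmonic function $h$. Chaining annuli inwards gives $h\gtrsim|x|^{-2n+1/4}$ in $B_1$. So B\^ocher's theorem yields
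$$h=cG+g,\qquad G=|x|^{-2n},\quad c>0,\quad g\text{ harmonic in }B_4 .$$

We claim that $g\geq0$. For fixed $N$, the functions $\min\{h_k,N\}$ are supersolutions in $B_{\Lambda_k}$. Testing the equation with $\eta^p(N-h_k)_+$ shows that their gradients are locally bounded in $L^p$. By (\ref{2.4}), a subsequence converges in $L^1_{loc}(\HH)$ to a function $H_N\geq0$ with $\nu_N:=-\Delta H_N\geq0$ in $\HH$. In $B_4$ we have $H_N=\min\{h,N\}$. The Riesz representation theorem gives $H_N\geq\int\Gamma(y^{-1}\,\cdot)\,d\nu_N(y)$. As $N\to\infty$, the measures $\nu_N$ converge in $B_4$ to the point mass $-c\Delta G$. Hence $h\geq cG$, as claimed.

Next we show that $g(0)\leq0$. Let $\eta$ be a smooth nonincreasing function of $|x|$, equal to $1$ in $B_1$ and supported in $B_2$. Apply (\ref{2.5}) to $h_k$ and $\eta_s=\eta\circ\delta_{1/s}$, with $0<s<1$. The left hand side is nonpositive because $\alpha\leq p^*$. By Proposition \ref{pro2.4}, $Zh_k\to Zh$ weakly in $L^2_{loc}(B_4\setminus\{0\})$. Therefore
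\begin{equation}\label{3.2}
\int\Big[(Zh+nh)\nabla h\cdot\nabla\eta_s-\frac12|\nabla h|^2Z\eta_s\Big]\leq0 .
\end{equation}
Insert $h=cG+g$. The terms quadratic in $G$ cancel pointwise, since $ZG=-2nG$ and $\eta_s$ depends only on $|x|$. On $B_{2s}$ we have $g=g(0)+O(s)$, $Zg=O(s)$ and $\nabla g=O(1)$. So the left hand side of (\ref{3.2}) equals
$$n\,c\,g(0)\int\nabla G\cdot\nabla\eta+O(s).$$
The last integral is positive, and thus $g(0)\leq0$.

By the strong maximum principle $g\equiv0$, and the normalization forces $c=1$. The limit does not depend on the subsequence, so (a) holds when $r_k\leq\rho_k$. Suppose that $\rho_k<L_k$ along a subsequence, and take $r_k=\rho_k$. Then all radii in $[\rho_k,\frac32\rho_k]$ are good for large $k$, against the definition of $\rho_k$. Hence $\rho_k=L_k$ for large $k$, and (a) is proved.

For (b), test the equation with $\eta_{r_k}$, where $r_k$ is as in (a):
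$$(m_kr_k^\gamma)^{p-1}\int A(\nabla h_k)\cdot\nabla\eta=\int\eta_{r_k}u_k^{\alpha-1}.$$
Since $(2n-\frac14)(2^*-1)>Q$, the right hand side tends to $\int U^{2^*-1}$ by (\ref{3.1}) and dominated convergence. The integral on the left tends to $\int\nabla G\cdot\nabla\eta>0$. Together with (a), this shows that $|x_k|^\gamma u_k(x_k)$ tends to a fixed positive constant whenever $|x_k|\to\infty$ and $|x_k|\leq L_k$. The same holds along subsequences. As $u_k\to U$ locally, (b) follows.
\end{proof}

\begin{lemma}\label{lem3.3}
If $\eps$ is small, there is $c_0=c_0(n)\in(0,\frac12)$ such that $B_{c_0}$ is simple for every positive solution of (\ref{1.5}) in $B_1$ with $p+\sigma\leq\alpha\leq p^*$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem3.3}]
For $x\in B_1$ let $R(x)$ be the supremum of all $r\leq1-|x|$ such that $B_r(x)$ is simple. This function is positive and $1$-Lipschitz. If the lemma fails, there is a sequence of solutions with $R_k(0)\to0$. Choose $\Lambda_k\to\infty$ with $\Lambda_kR_k(0)\to0$. Apply (\ref{2.2}) to $1/R_k$ at $x=0$, and rescale by $R_k(y)$ around the point $y$ so obtained. We get a sequence of solutions, again called $u_k$, whose domains contain $B_{\Lambda_k}$ and for which
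\begin{equation}\label{3.3}
B_2\text{ is not simple},\qquad B_{1/3}(x)\text{ is simple for all }x\in B_{\Lambda_k}.
\end{equation}

Cover $\HH$ by a locally finite family of balls $B_{1/6}(q_i)$. Pass to a subsequence such that, for each $i$, the supremum of $M_k$ over $B_{1/6}(q_i)$ either stays bounded or tends to infinity. In the second case we may assume that poles of $B_{1/3}(q_i)$ converge to a point of $\overline B_{1/6}(q_i)$. Let $S$ be the set of these limit points. It is locally finite, and $M_k$ is locally bounded in $\HH\setminus S$.

\emph{Case 1: $S$ is empty.} By Proposition \ref{pro2.1} and the strong maximum principle, a subsequence converges either to $0$ or, with $\alpha\to2^*$, to some $U^{y,r}$. By the choice of $K_0$, the ball $B_2$ is then simple for large $k$. This contradicts (\ref{3.3}).

\emph{Case 2: $S$ is not empty.} Let $s\in S$. The ball $B_{1/8}(s)$ is simple with poles $y_k\to s$, and the maximum of $M_k$ over its closure tends to infinity. The maximum points $x_k$ satisfy $d(x_k,y_k)\leq K_0/M_k(x_k)$, so $x_k\to s$. By Lemma \ref{lem3.1} we may apply Lemma \ref{lem3.2} to $u_k^{x_k,\lambda_k}$ with $L_k=r_k=1/(40\lambda_k)$. We obtain positive numbers $b_k(s)\to0$ such that
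\begin{equation}\label{3.4}
u_k/b_k(s)\to d(\cdot,s)^{-2n}\qquad\text{in }B_{1/10}(s)\setminus\{s\}.
\end{equation}

Fix one $s\in S$. The set $\HH\setminus S$ is connected, so by the Harnack inequality a subsequence of $u_k/b_k(s)$ converges there to a positive harmonic function. By analyticity this function is $d(\cdot,s)^{-2n}$. If $S$ contained a second point $s'$, then (\ref{3.4}) at $s'$ would make the same function a positive multiple of $d(\cdot,s')^{-2n}$ near $s'$, which is absurd. Hence $S=\{s\}$, and $M_k\to0$ locally uniformly away from $s$. So for large $k$ the inequality $d(x,y_k)M_k(x)\leq K_0$ holds in $B_2\setminus B_{1/8}(s)$ as well as in $B_{1/8}(s)$. Again $B_2$ is simple, against (\ref{3.3}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
\emph{Step 1: nonexistence and decay.} Let $u$ be a positive solution in $\HH$, with $p<\alpha\leq p^*$. By Lemmas \ref{lem2.5} and \ref{lem3.3} and scaling, every ball $B_R$ is simple. Its pole $y_R$ satisfies $|y_R|\leq K_0/M(0)$. Letting $R\to\infty$ along a suitable sequence, we see that $\HH$ is simple. In particular $u$ tends to $0$ at infinity and attains its maximum.

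Now let $u_k$ be any sequence of solutions in $\HH$. We use Lemma \ref{lem3.1}, Lemma \ref{lem3.2} with $L_k=\infty$, and Lemma \ref{lem2.3}. After transformations (\ref{1.3}) they give $\alpha\to2^*$ and, for large $k$,
\begin{equation}\label{3.5}
u_k\to U,\qquad u_k\simeq(1+|x|)^{-\gamma},\qquad|\nabla u_k|\lesssim(1+|x|)^{-\gamma-1}.
\end{equation}
In particular $u_k\in\dot W^{1,p}(\HH)$.

Fix a large $k$ and let $R\geq1$. Apply (\ref{2.5}) to $w=R^\gamma u_k\circ\delta_R$, for which $\mu=R^{p-\gamma(\alpha-p)}\leq1$, with $\eta$ as in the proof of Lemma \ref{lem3.2}. By (\ref{3.5}) and Proposition \ref{pro2.4}, the right hand side is bounded independently of $R$. The left hand side equals
$$\Big(\frac Q{p^*}-\frac Q\alpha\Big)R^\gamma\int\eta_Ru_k^\alpha .$$
Letting $R\to\infty$, we get $\alpha=p^*$. The sequence was arbitrary, so (i) and the second assertion of (ii) hold when $\eps$ is small.

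\emph{Step 2: the Harnack inequality.} By scaling we take $R=1$. Suppose that a sequence of solutions in $B_3$, with $\alpha=p^*$, satisfies
$$P_k:=\Big(\sup_{B_1}u_k\Big)\Big(\inf_{B_2}u_k\Big)^{p-1}\to\infty .$$
Let $x_k'$ be a maximum point of $u_k$ in $\overline B_1$. Then $M_k(x_k')\to\infty$. By Lemma \ref{lem3.3} the ball $B_{c_0}(x_k')$ is simple. Let $x_k$ be a maximum point of $u_k$ in its closure. Both $x_k$ and $x_k'$ lie within $K_0/M_k(x_k')$ of the pole, so Lemma \ref{lem3.1} applies, and $\lambda_k\to0$.

Choose $s_k\to0$ so slowly that $s_k/\lambda_k\to\infty$ and $P_ks_k^{Q-p}\to\infty$. Apply Lemma \ref{lem3.2}(b) to $u_k^{x_k,\lambda_k}$ with $L_k=s_k/\lambda_k$. Since $ap=Q-p=(p-1)\gamma$, it gives
$$P_k\lesssim\lambda_k^{-a}\big(\lambda_k^{-a}L_k^{-\gamma}\big)^{p-1}=s_k^{p-Q}.$$
This is a contradiction, and (iii) follows.

\emph{Step 3: uniqueness.} Suppose that $u_k$ and $\tilde u_k$ are sequences of solutions in $\HH$, with the same $F_k$ and $\alpha=p^*$, such that $\tilde u_k$ is never of the form $u_k^{y,r}$. We may assume that both satisfy (\ref{3.5}).

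Choose $\zeta_1,\dots,\zeta_Q\in C_0^\infty(\HH)$ with $\int\zeta_iY_j=\delta_{ij}$. The map
$$(y,r)\mapsto\Big(\int\zeta_i\,(U^{y,r}-U)\Big)_{1\leq i\leq Q}$$
vanishes at $(0,1)$ and is a local diffeomorphism there. The maps obtained by replacing $U^{y,r}$ with $u_k^{y,r}$ or $\tilde u_k^{y,r}$ converge to it uniformly near $(0,1)$. By degree theory they have zeros tending to $(0,1)$. So we may keep (\ref{3.5}) and arrange in addition that
\begin{equation}\label{3.6}
\int\zeta_i(\tilde u_k-u_k)=0,\qquad1\leq i\leq Q .
\end{equation}

Put
$$\cA_k=\cA(\nabla\tilde u_k,\nabla u_k),\qquad V_k=(\alpha-1)\int_0^1\big(u_k+\tau(\tilde u_k-u_k)\big)^{\alpha-2}d\tau .$$
The matrix $\cA_k$ is defined almost everywhere by Lemma \ref{lem2.6}, and $\cA_k\simeq W_kI$ with $W_k=(|\nabla u_k|+|\nabla\tilde u_k|)^{p-2}$. Since $\gamma(\alpha-2)\to4$, we have $0<V_k\lesssim(1+|x|)^{-3}$ for large $k$. Let $\phi_k$ be a multiple of $\tilde u_k-u_k$ with $\int V_k\phi_k^2=1$. It belongs to $\dot W^{1,p}(\HH)$ and may be used as a test function. Thus
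\begin{equation}\label{3.7}
-\dv(\cA_k\nabla\phi_k)=V_k\phi_k,\qquad\int\cA_k\nabla\phi_k\cdot\nabla\phi_k=\int V_k\phi_k^2=1 .
\end{equation}

We next estimate the weight. Given $x\in\HH$, let $r=\frac14(1+|x|)$ and $w=r^\gamma u_k(x\,\delta_r\,\cdot)$. By (\ref{3.5}), $w\simeq1$ and $-\Delta_Fw\simeq r^{-\frac p{p-1}}$ in $B_2$. Apply Lemma \ref{lem2.6} to $w$, and cover each dyadic annulus by a bounded number of such balls $B_r(x)$. We obtain $\beta,N>0$, independent of $k$, such that
$$\frac1{|B_R|}\int_{B_R}|\nabla u_k|^{-\beta}\lesssim R^N\qquad\text{for }R\geq1 .$$
The gradients are bounded, so $W_k+W_k^{-1}\lesssim|\nabla u_k|^{-|p-2|}$. Since $p\to2$, H\"older's inequality shows that for each fixed $s<\infty$ and all large $k$,
\begin{equation}\label{3.8}
\Big(\frac1{|B_R|}\int_{B_R}(W_k+W_k^{-1})^s\Big)^{1/s}\lesssim R^{N|p-2|/\beta}\leq R^{1/2}\qquad\text{for }R\geq1 .
\end{equation}

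Fix $q<2$ with $\frac1q-\frac12<\frac1Q$. From (\ref{3.7}), H\"older's inequality and (\ref{3.8}) with $s=\frac q{2-q}$, we get
\begin{equation}\label{3.9}
\|\nabla\phi_k\|_{L^q(B_R)}\lesssim R^{\frac Qq-\frac Q2+\frac14}\qquad\text{for }R\geq1 .
\end{equation}
Integration by parts against the fundamental solution gives
$$|\phi_k(x)|\lesssim\int|\nabla\phi_k(y)|\,d(x,y)^{1-Q}\,dy .$$
Let $x\in B_R$. Summing (\ref{3.9}) over dyadic annuli, we see that the points $y\notin B_{2R}$ contribute $\lesssim R^{\frac54-\frac Q2}$. By Young's convolution inequality and (\ref{3.9}), the contribution of $B_{2R}$ has $L^2(B_R)$ norm $\lesssim R^{1+\frac Q2-\frac Qq}\|\nabla\phi_k\|_{L^q(B_{2R})}\lesssim R^{\frac54}$. This proves the first of the following bounds, and the second follows from the decay of $V_k$:
\begin{equation}\label{3.10}
\int_{B_R}\phi_k^2\lesssim R^{5/2},\qquad\int_{\HH\setminus B_R}V_k\phi_k^2\lesssim R^{-1/2}.
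\end{equation}

By (\ref{3.9}), (\ref{3.10}) and the compact Sobolev embedding, along a subsequence $\phi_k\to\phi$ in $L^2_{loc}$ and $\nabla\phi_k\to\nabla\phi$ weakly in $L^q_{loc}$. Also $V_k\to(2^*-1)U^{2^*-2}$ locally uniformly. The second bound in (\ref{3.10}) then gives
$$(2^*-1)\int U^{2^*-2}\phi^2=1 ,$$
so $\phi\neq0$.

Off the $t$-axis $\nabla U\neq0$, and hence $\cA_k\to I$ almost everywhere. By (\ref{3.8}) the convergence holds in $L^s_{loc}$ for every $s<\infty$. So we may pass to the limit in (\ref{3.7}), and $\phi$ solves (\ref{2.1}). Moreover $\cA_k^{1/2}\nabla\phi_k\to\nabla\phi$ weakly, which gives $\int|\nabla\phi|^2\leq1$. Thus $\phi$ differs from an element of $\dot W^{1,2}(\HH)$ by a constant. The constant is zero by the first bound in (\ref{3.10}), because $Q>\frac52$.

By Proposition \ref{pro2.1}, $\phi$ is a linear combination of $Y_1,\dots,Y_Q$. By (\ref{3.6}) all its coefficients vanish. This contradicts $\phi\neq0$ and completes the proof.
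\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
By \cite{Va}, extremals of (\ref{1.2}) exist and are bounded. They solve the Euler--Lagrange equation, so they are continuous. If $w$ is an extremal, then so is $|w|$, and a multiple of $|w|$ solves (\ref{1.1}) with $\alpha=p^*$. This solution is positive by the Harnack inequality of \cite{CDG}, so $w$ has one sign. Theorem \ref{Thm1}(ii) now gives all the assertions except the symmetry.

Left translations are affine maps of $\R^{2n+1}$. So we can choose a positive solution $U_p$ for which the bounded set $\{U_p\geq\frac12\max U_p\}$ has its barycentre at $0$. Identify $\R^{2n}$ with $\mathbb C^n$. Let $\kappa$ be a unitary rotation in $z$, or the map $(z,t)\mapsto(\bar z,-t)$. Then $U_p\circ\kappa$ is a solution, so it equals $U_p^{y,r}$ for some $y,r$. Comparing maxima gives $r=1$, and comparing barycentres gives $y=0$. Hence $U_p$ depends only on $|z|$ and $|t|$.
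\end{proof}

\end{document}
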